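\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}

\title{Entropy violation and blow-up of ENO and WENO schemes for scalar conservation laws with a convex flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the classical finite volume ENO and WENO schemes need not converge to the entropy solution of a scalar conservation law with a convex flux. With the Godunov flux, the ENO scheme of any order $k\geq3$ has explicit steady profiles of bounded variation which converge to an expansion shock. For the Burgers equation, it also has self-similar solutions which blow up in finite time, however small the CFL number. The WENO scheme of any order $2r-1\geq5$, with a fixed parameter $\varepsilon$ in its weights, amplifies arbitrarily small oscillations to an amplitude independent of the mesh. This holds for the Godunov, Engquist--Osher and local Lax--Friedrichs fluxes. Finally, we construct mesh-independent initial data, compactly supported and H\"older continuous with every exponent below one, for which the fully discrete ENO approximations are unbounded and the WENO approximations do not converge in $L^\infty(0,T;L^1)$.
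\end{abstract}

\section{Introduction}

Essentially non-oscillatory (ENO) schemes were introduced in the 1980s \cite{HEOC,SO} and were followed by their weighted versions (WENO) \cite{LOC,JS}. They reach any order of accuracy by adapting the reconstruction stencil to the data, and they are among the most widely used shock-capturing methods \cite{Shu}.

However, their convergence for discontinuous solutions has remained an open problem, even for the Burgers equation with an exact Riemann solver. The problem has two parts. Do the approximations remain bounded and compact? If they do, is their limit the entropy solution?

The second-order ENO scheme is total variation diminishing (TVD); see the review \cite{Fj}. At higher orders, Fjordholm, Mishra and Tadmor proved that the ENO reconstruction preserves the sign of the jumps and bounds their size \cite{FMT1}, and used this to build the entropy stable TeCNO schemes \cite{FMT2}. Li and Wu recently showed that the coercivity conjecture behind the convergence theory of TeCNO depends on the parity of the order \cite{LW}. These results concern the reconstruction or a modified scheme. On the negative side, a loss of accuracy of ENO schemes was observed numerically in \cite{RM}, and computations with nonconvex fluxes show that WENO and other high-resolution schemes may select a wrong weak solution \cite{KPP,QS}. To our knowledge, neither a convergence proof nor a counterexample has been published for the unmodified schemes with a convex flux.

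The objective of this work is to answer both questions in the negative. We use an idea from Renac's analysis of stationary shocks for discontinuous Galerkin methods \cite{Renac}, which itself follows Lerat's exact discrete profiles \cite{Lerat}. Under suitable inequalities on the traces, the Godunov flux depends on only one trace at each interface. The discrete equations can then be solved explicitly, and the inequalities checked afterwards. In \cite{Renac} the shock is admissible, and neither trace of the shock cell is prescribed. We reverse the two states, so that one cell has both traces prescribed, and find that the ENO stencils can meet this additional condition. The result is a steady expansion shock, a defect known for the Lax--Wendroff scheme \cite{HHL}.

For the Burgers equation, the same reduction applies to profiles which keep their shape while their amplitude grows. One of our profiles is the sequence $\dots,-1,0,1,-1,0,1,\dots$, which is classical in the study of the nonlinear instability of centered differences \cite{Fo,KO}. We show that upwinding and stencil adaptation do not remove this instability from ENO schemes of order at least six, or from WENO schemes at small amplitude. Profiles of period eight cover the remaining ENO orders. Superposing such profiles at widely separated scales then gives counterexamples with a fixed initial condition.

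The paper is organized as follows. Section~\ref{s:model} describes the schemes. Steady expansion shocks for a general convex flux are constructed in section~\ref{s:steady}, and self-similar solutions for the Burgers equation in section~\ref{s:self}. Section~\ref{s:fixed} proves nonconvergence for a fixed initial condition. The scope of the results is discussed in section~\ref{s:concl}.

\section{Model problem and discretization}\label{s:model}

\subsection{Nonlinear scalar equation}

We consider
\begin{equation}\label{pde}
\partial_tu+\partial_xf(u)=0\quad\text{in }\mathbb R\times(0,\infty),\qquad u(\cdot,0)=u_0,
\end{equation}
where $f\in C^1(\mathbb R)$ is strictly convex and has its minimum at $\hat u$. For $u_0\in L^1\cap L^\infty$, the unique entropy solution satisfies $\|u(t)\|_\infty\leq\|u_0\|_\infty$ and is continuous in time with values in $L^1$ \cite{Kr}. The Burgers equation corresponds to $f(u)=u^2/2$.

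\subsection{Finite volume formulation}

The cells are $I_j=[jh,(j+1)h]$, with centers $x_j$ and interfaces $x_{j\pm1/2}$. The semi-discrete scheme for the cell averages is
\begin{equation}\label{scheme}
h\frac{du_j}{dt}=N_j(u):=F_{j-1/2}-F_{j+1/2},\qquad F_{j+1/2}=\hat f(u^-_{j+1/2},u^+_{j+1/2}).
\end{equation}
Here $u^-_{j+1/2}$ and $u^+_{j-1/2}$ are the right and left traces reconstructed in cell $j$. We write $u_h$ for the piecewise constant function with values $u_j$. Unless otherwise stated, $\hat f$ is the Godunov flux
\begin{equation}\label{god}
\hat f(v,w)=\max\{f(\max(v,\hat u)),\,f(\min(w,\hat u))\}.
\end{equation}
For the Burgers equation we also consider the Engquist--Osher (EO) and local Lax--Friedrichs (LLF) fluxes,
\[
\tfrac12\max(v,0)^2+\tfrac12\min(w,0)^2
\quad\text{and}\quad
\tfrac14(v^2+w^2)+\tfrac12\max(|v|,|w|)(v-w).
\]
For that equation, all three fluxes are continuous, positively homogeneous of degree two, and satisfy $\hat f(-w,-v)=\hat f(v,w)$.

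The polynomial of a stencil of $l$ consecutive cells is the polynomial of degree at most $l-1$ with the given averages on these cells. It is the derivative of the interpolant of the primitive of $u_h$ at the $l+1$ interfaces. Its traces do not depend on $h$.

\subsubsection{ENO reconstruction}

Let $\delta u(c)=u(c+\frac12)-u(c-\frac12)$, with $u(j)=u_j$. The reconstruction of order $k$ in cell $j$ \cite{HEOC} starts from $c_1=j$. For $l=1,\dots,k-1$, it chooses
\begin{equation}\label{select}
c_{l+1}\in\{c_l-\tfrac12,\,c_l+\tfrac12\}\quad\text{which minimizes }|\delta^lu(c_{l+1})|.
\end{equation}
The traces are those of the polynomial of the $k$ cells centered at $c_k$. Ties may be broken in any way; none of our results depends on this choice.

\subsubsection{WENO reconstruction}

Let $P_{j,l}$, $0\leq l\leq r-1$, be the polynomials of the $r$ stencils of $r$ cells which contain cell $j$. The reconstruction of order $2r-1$ \cite{JS,Shu} is
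\begin{equation}\label{weno}
u^-_{j+1/2}=\frac{\sum_l d_l(\varepsilon+\beta_l)^{-2}P_{j,l}(x_{j+1/2})}{\sum_l d_l(\varepsilon+\beta_l)^{-2}},
\end{equation}
and the left trace is defined by reflection. The parameter $\varepsilon>0$ is fixed; the usual value is $10^{-6}$. We use only two properties of (\ref{weno}). First, the $\beta_l$ are nonnegative quadratic forms in the neighboring averages, with coefficients independent of $h$. Second, the $d_l$ are positive, have sum one, and $\sum_ld_lP_{j,l}(x_{j+1/2})$ is the right trace of the polynomial of the stencil $\{j-r+1,\dots,j+r-1\}$.

\subsection{Time discretization}

We use any explicit Runge--Kutta method with $\sigma$ stages,
\begin{equation}\label{rk}
u^{(i)}=u^n+\frac{\Delta t_n}h\sum_{l<i}a_{il}N(u^{(l)}),\qquad
u^{n+1}=u^n+\frac{\Delta t_n}h\sum_ib_iN(u^{(i)}),
\end{equation}
such that $a_{il}\geq0$, $b_i\geq0$ and $\sum_ib_i=1$. This class includes the forward Euler method, the second- and third-order TVD methods of \cite{SO}, and the classical fourth-order method. Given $\mu>0$, the time step is either \emph{fixed}, $\Delta t_n=\mu h$, or \emph{adaptive}, $\Delta t_n=\mu h/\|u^n\|_\infty$. For the Burgers equation, the adaptive step keeps the CFL number equal to $\mu$. We set $t_n=\sum_{l<n}\Delta t_l$, and $u_h(t)=u_h^n$ for $t_n\leq t<t_{n+1}$.

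The residual $N_j$ depends only on the cells $|i-j|\leq k$, where $k$ stands for $r$ in the WENO case. One time step therefore propagates information over at most $\sigma k$ cells.

\section{Steady expansion shocks for general convex fluxes}\label{s:steady}

Let $u_L<\hat u<u_R$ with $f(u_L)=f(u_R)=f_\infty$. The stationary jump from $u_L$ to $u_R$ is a weak solution of (\ref{pde}), whereas the entropy solution with the same data is a rarefaction wave. By (\ref{god}), $\hat f(u^-,u^+)=f_\infty$ whenever
\begin{equation}\label{traces}
u^-=u_R\ \text{ and }\ u^+\geq u_L,\qquad\text{or}\qquad u^+=u_L\ \text{ and }\ u^-\leq u_R.
\end{equation}
These are the trace conditions of \cite{Renac} with the two states exchanged. We satisfy them with geometric sequences, whose ratio is given by the following lemma.

\begin{lemma}\label{l:root}
Let $k\geq3$. The equation
\begin{equation}\label{root}
\sum_{l=2}^k\frac{z^{l-1}}{l(l-1)}=1
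\end{equation}
has a unique positive root $z=1+\rho$, and $0<\rho<1$. With $\Lambda=\sum_{l=1}^kz^{l-1}/l$, we have
\begin{equation}\label{rootprop}
\Lambda>2,\qquad \rho\Lambda=z^k/k,\qquad 1<(1-1/k)z^k<2.
\end{equation}
Moreover, for the sequence $v_j=(-\rho)^j$, the polynomial of the stencil $\{0,\dots,k-1\}$ has left trace $\Lambda$ and right trace $0$ in cell $0$.
\end{lemma}

\begin{proof}
The left-hand side of (\ref{root}) is increasing. It equals $1-1/k$ at $z=1$ and exceeds $1$ at $z=2$, which locates the root. Comparing $1/l$ with $1/(l(l-1))$ gives $\Lambda>2$. Since $1/(l(l-1))=1/(l-1)-1/l$, equation (\ref{root}) reads $z(\Lambda-z^{k-1}/k)-(\Lambda-1)=1$, that is, $\rho\Lambda=z^k/k$. The bound $z^{l-1}<z^k$ in (\ref{root}) gives $(1-1/k)z^k>1$.

For the upper bound, insert $z^{l-1}\geq1+(l-1)\rho$ in (\ref{root}). This gives $\rho\leq1/(kT_k)$ with $T_k=\sum_{l=2}^k1/l$. For $k=3,4,5$ we obtain $z\leq\frac75,\frac{16}{13},\frac{89}{77}$, hence $z^k<2.8,\ 2.3,\ 2.1$, which suffices. For $k\geq6$ we have $z^k\leq e^{1/T_k}\leq e^{20/29}<2$.

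Finally, take $h=1$. The interpolant of the primitive of $v$ at $0,\dots,k$ is $W(x)=\sum_{l=1}^k\binom xl(-z)^{l-1}$. The derivative of $\binom xl$ is $(-1)^{l-1}/l$ at $x=0$, and $(-1)^l/(l(l-1))$ at $x=1$ when $l\geq2$. Hence $W'(0)=\Lambda$, and $W'(1)=0$ by (\ref{root}).
\end{proof}

\begin{theorem}[Steady expansion shocks]\label{t:steady}
Let $k\geq3$ and $(1-1/k)z^k-1<\theta\leq1$. Set $A=2/\Lambda$, $B=\theta A/\rho$ and
\begin{equation}\label{V}
V_j=1-A(-\rho)^j,\qquad V_{-1-j}=-1-B(-\rho)^j,\qquad j\geq0.
\end{equation}
Then $u_j=\frac12(u_L+u_R)+\frac12(u_R-u_L)V_j$ is a steady solution of the ENO scheme of order $k$ with the Godunov flux, and of all its time discretizations (\ref{rk}). Its total variation is finite and independent of $h$, and its $L^1$ distance to the expansion shock from $u_L$ to $u_R$ is $O(h)$.
\end{theorem}

\begin{proof}
By (\ref{rootprop}), the range of $\theta$ is nonempty, $\theta>0$ and $A<1$. The reconstruction commutes with affine changes of the data, so it suffices to check (\ref{traces}) for $V$, with $u_L=-1$ and $u_R=1$.

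We first show that every cell $j\geq0$ always extends its stencil to the right. Let $\Delta$ be the forward difference. At step $l$, cell $j$ compares $|\Delta^lV_{j-1}|$ with $|\Delta^lV_j|=Az^l\rho^j$. For $j\geq1$ the latter is smaller, because $\rho<1$. For $j=0$, the value $V_{-1}$ lies below the continuation $1+A/\rho$ of the right tail by $D=2+B+A/\rho$. Thus
\[
(-1)^{l+1}\Delta^lV_{-1}=D-Az^l/\rho .
\]
This exceeds $Az^l$ if $\rho D/A>z^{l+1}$. The last inequality holds for all $l\leq k-1$, since
\[
\rho D/A=\rho\Lambda+\theta+1=z^k/k+\theta+1>z^k.
\]

Next we show that every cell $j\leq-1$ always extends its stencil to the left. Put $\tilde V_j=V_{-1-j}$. As before, only the first cell needs attention. We have $|\Delta^l\tilde V_0|=Bz^l$ and, since $\tilde V_{-1}=1-A$,
\[
(-1)^l\Delta^l\tilde V_{-1}=Bz^l/\rho+2-A-B/\rho .
\]
Using $(1-\rho)z^l\geq1-\rho^2$, we obtain
\[
|\Delta^l\tilde V_{-1}|-|\Delta^l\tilde V_0|\geq2-A-\frac B\rho\big(1-(1-\rho)z^l\big)\geq2-A-B\rho\geq2-2A>0.
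\]

The traces now follow from Lemma~\ref{l:root}. Cell $j\geq0$ has right trace $1$ and left trace $1-2(-\rho)^j\geq-1$, with equality for $j=0$. Cell $-1-j$ has left trace $-1$ and right trace $-1-2\theta(-\rho)^j/\rho\leq1$. The first alternative in (\ref{traces}) therefore holds at the interfaces $\frac12,\frac32,\dots$, and the second at $-\frac12,-\frac32,\dots$. All fluxes equal $f_\infty$, so $N(u)=0$. The last assertions follow from $\rho<1$.
\end{proof}

Thus ENO approximations may be uniformly bounded, have uniformly bounded variation and converge strongly, also at $t=0$, while their limit violates the entropy condition. In particular, no compactness estimate can by itself imply that the limit is admissible. For $k=2$ the root of (\ref{root}) gives $\rho=1$, and the tails no longer decay.

\section{Self-similar discrete solutions for the Burgers equation}\label{s:self}

From now on $f(u)=u^2/2$. We look for periodic sequences $U$ such that
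\begin{equation}\label{ray}
N(sU)=g(s)U\qquad\text{for all }s>0.
\end{equation}
On such a ray, the scheme reduces to the scalar equation $h\,ds/dt=g(s)$. Likewise, (\ref{rk}) reduces to the same Runge--Kutta method for this equation, as long as the stage values are positive.

\subsection{Sequences of period three}

Let $U^*$ be the sequence of period three with $U^*_{-1}=-1$, $U^*_0=0$, $U^*_1=1$, and define
\[
\alpha_l=\frac{3^{l-1}\,l!\,(l-1)!}{(2l)!},\qquad S_m=\sum_{l=1}^m\alpha_l .
\]
Since $\alpha_{l+1}=3l\alpha_l/(4l+2)$, the sequence $\alpha_l=\frac12,\frac14,\frac3{20},\dots$ is decreasing.

\begin{lemma}\label{l:three}
Let $v$ have period three and zero mean, and let $P$ be the polynomial of the stencil $\{-m,\dots,m\}$, in a coordinate such that $x_j=j$. Then
\[
P(\tfrac12)=S_m(v_0+v_1)+2\alpha_{m+1}v_0 .
\]
If $v=U^*$, then also $P(\frac32)=3\alpha_m$.
\end{lemma}

\begin{proof}
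We have $\delta^2v=-3v$. Let $Q_l(x)=\prod_{i=1}^l(x^2-(i-\frac12)^2)$. Newton's formula with the nodes $-\frac12,\frac12,\frac32,-\frac32,\frac52,\dots$ shows that a primitive of $P$ is
\[
v_0x+\sum_{l=1}^m\frac{(-3)^{l-1}}{(2l)!}\,Q_l(x)\Big[v_1-v_0-\frac{3v_0(x-l-\frac12)}{2l+1}\Big].
\]
Now $Q_l(\frac12)=0$ and $Q_l'(\frac12)=(-1)^{l-1}l!\,(l-1)!$. Hence
\[
P(\tfrac12)=v_0+\sum_{l=1}^m\alpha_l\Big[v_1+v_0-\frac{l+2}{2l+1}v_0\Big].
\]
The first formula follows, because $\alpha_l(l+2)/(2l+1)=2\alpha_l-2\alpha_{l+1}$ and $2\alpha_1=1$.

For the second, $Q_1'(\frac32)=3$ and $Q_l'(\frac32)=(-1)^l(l+1)!\,(l-2)!$ when $l\geq2$. With $v_0=0$ and $v_1=1$, this gives $P(\frac32)=\frac32-\sum_{l=2}^m\alpha_l(l+1)/(l-1)$. The sum telescopes, since its general term is $3\alpha_{l-1}-3\alpha_l$.
\end{proof}

\subsection{Blow-up of ENO schemes}

The next lemma shows that a point of odd symmetry traps the stencils which come close to it.

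\begin{lemma}\label{l:trap}
Let $u_{c+j}=-u_{c-j}$ for some integer $c$ and all $j$, and assume that $\delta^{2i}u(c+1)\neq0$ for $2\leq2i\leq k-1$. If the selection (\ref{select}) for some cell gives $|c_l-c|\leq\frac12$ for some $l\leq k$, then the ENO polynomial of this cell is the polynomial of the stencil $\{c-m,\dots,c+m\}$, where $m=\lfloor k/2\rfloor$.
\end{lemma}

\begin{proof}
By symmetry, $\delta^{2i}u(c)=0$ and $\delta^{2i}u(c\pm1)\neq0$. So a center $c\pm\frac12$ is followed by $c$, and the center $c$ is followed by $c\pm\frac12$. This proves the claim for odd $k$. For $k=2m$, the polynomial of $\{c-m,\dots,c+m\}$ is odd about $x_c$ and thus has degree at most $2m-1$. It is therefore also the polynomial of both stencils of $2m$ cells centered at $c\pm\frac12$.
\end{proof}

\begin{theorem}[Self-similar ENO profiles]\label{t:eno}
Let $k\geq3$ and use the Godunov flux. There exist $\lambda>0$ and a periodic sequence $U$ with zero mean, one of whose entries is $1$, such that (\ref{ray}) holds with $g(s)=\lambda s^2$. For $k\geq6$ one can take $U=U^*$. For $k=3,4,5$ one can take
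\begin{equation}\label{eight}
(U_0,\dots,U_7)=(0,a,b,1,0,-1,-b,-a),\qquad U_{j+8}=U_j,
\end{equation}
with suitable $a$ and $b$.
\end{theorem}

\begin{proof}
By homogeneity it suffices to take $s=1$. The orders $3$, $4$ and $5$ are treated in the appendix.

Let $k\geq6$, so that $m=\lfloor k/2\rfloor\geq3$. We have $\delta^{2i}U^*(1)=(-3)^i\neq0$. Since $\delta U^*(\pm\frac12)=1$ and $\delta U^*(\pm\frac32)=-2$, cells $\pm1$ choose $c_2=\pm\frac12$. By Lemma~\ref{l:trap}, cells $-1$, $0$ and $1$ all use the odd polynomial $P$ of Lemma~\ref{l:three}.

The pairs $(u^-,u^+)$ are therefore $\pm(S_m,S_m)$ at the interfaces $\pm\frac12$, and $(3\alpha_m,-3\alpha_m)$ at the interfaces $\pm\frac32$. Hence $F_{\pm1/2}=\frac12S_m^2$ and $F_{\pm3/2}=\frac12(3\alpha_m)^2$. This gives $N(U^*)=\lambda U^*$ with $\lambda=\frac12(S_m^2-9\alpha_m^2)$, which is positive because $S_m\geq\frac9{10}$ and $3\alpha_m\leq\frac9{20}$.
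\end{proof}

For $k\geq6$ the same traces give $\lambda=\frac12S_m^2-9\alpha_m^2>0$ for the EO flux and $\lambda=\frac12S_m^2-\frac{27}2\alpha_m^2>0$ for the LLF flux. For $k=4,5$, the two traces at an interface never have opposite signs (see the appendix), so the EO and Godunov fluxes coincide on the profile.

\begin{corollary}[Finite time blow-up]\label{c:blow}
For every $s_0>0$, the sequence $u_j(t)=s_0U_j/(1-\lambda s_0t/h)$ solves (\ref{scheme}) and blows up at time $h/(\lambda s_0)$. For any method (\ref{rk}) with adaptive steps and any $\mu>0$, the solution with data $s_0U$ satisfies $\|u^n\|_\infty\to\infty$, while
\begin{equation}\label{time}
t_n\leq\frac{(1+\lambda\mu)h}{\lambda s_0}\qquad\text{for all }n.
\end{equation}
\end{corollary}

\begin{proof}
The first assertion is immediate. In (\ref{rk}) we have $u^n=s_nU$, and all stage amplitudes are at least $s_n$. Thus, for any time steps,
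\begin{equation}\label{step}
s_{n+1}\geq s_n+\lambda s_n^2\,\Delta t_n/h .
\end{equation}
With adaptive steps, $s_{n+1}\geq(1+\lambda\mu/\|U\|_\infty)s_n$, so $s_n\to\infty$. Moreover, (\ref{step}) and $\Delta t_n\leq\mu h/s_n$ imply
\[
\frac1{s_n}-\frac1{s_{n+1}}\geq\frac{\lambda\,\Delta t_n}{(1+\lambda\mu)h}.
\]
Summing over $n$ gives (\ref{time}).
\end{proof}

Take $s_0=Lh$ with $L$ fixed. The data are then the cell averages of periodic functions with bounded Lipschitz constants which tend to zero uniformly, yet the blow-up time is $1/(\lambda L)$ on every mesh. No mesh-independent bound on the maximum norm or on the total variation can therefore hold for $k\geq3$. This threshold is sharp, since the schemes of orders one and two are TVD and bounded under a CFL condition \cite{Fj}.

\subsection{Amplification by WENO schemes}

\begin{theorem}[Self-similar WENO profiles]\label{t:weno}
Let $r\geq3$ and use the Godunov, EO or LLF flux. Then $U^*$ satisfies (\ref{ray}), and there are constants $\gamma,c_*>0$, independent of $\varepsilon$ and $h$, such that
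\begin{equation}\label{gamma}
\tfrac12\gamma s^2\leq g(s)\leq2\gamma s^2\qquad\text{for }0<s\leq c_*\sqrt\varepsilon .
\end{equation}
Consequently, the solution of (\ref{scheme}) with data $LhU^*$, $L>0$, has amplitude at least $c_*\sqrt\varepsilon$ for all $t\geq2/(\gamma L)$ in its interval of existence.
\end{theorem}

\begin{proof}
The scheme commutes with shifts and with the map $(u_j)\mapsto(-u_{-j})$. So $N(sU^*)$ is odd and has period three, and it is therefore a multiple of $U^*$. The normalized weights in (\ref{weno}) are continuous functions of $s/\sqrt\varepsilon$, and they tend to $d_l$ as $s/\sqrt\varepsilon\to0$. Hence $g(s)=s^2\,\Gamma(s/\sqrt\varepsilon)$ with $\Gamma$ continuous on $[0,\infty)$. The value $\gamma=\Gamma(0)$ is obtained from the centered stencils of $2r-1$ cells.

Put $S=S_{r-1}\geq\frac34$ and $E=2\alpha_r\leq\frac3{10}$. We apply Lemma~\ref{l:three} with $m=r-1$ to the shifts and reflections of $U^*$. The right trace of cell $0$ is $S$, the right trace of cell $1$ is $E$, and the left trace of cell $1$ is $S+E$. Therefore
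\[
\gamma=\hat f(S,S+E)-\hat f(E,-E)=
\begin{cases}
\frac12S^2-\frac12E^2&\text{(Godunov)},\\
\frac12S^2-E^2&\text{(EO)},\\
\frac12S^2-\frac74E^2&\text{(LLF)}.
\end{cases}
\]
In each case $\gamma\geq\frac9{32}-\frac{63}{400}>0$, and (\ref{gamma}) follows by continuity.

Below the level $c_*\sqrt\varepsilon$ we have $h\,ds/dt\geq\frac12\gamma s^2$. This level is thus reached by the time $2h/(\gamma s_0)$, and it cannot be crossed downwards.
\end{proof}

\section{Nonconvergence for a fixed initial condition}\label{s:fixed}

The data of the previous sections depend on the mesh. We now initialize the schemes in the standard way, with the exact cell averages of one function $u_0$. Fix a continuous, concave and nondecreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$ and $\omega(d)/d\to\infty$ as $d\to0$. Let $X_\omega$ be the set of functions supported in $[0,1]$ such that $|u_0(x)-u_0(y)|\leq\omega(|x-y|)$. For instance, if $\omega(d)=d(1+\log(1/d))$ for $d\leq1$ and $\omega=1$ beyond, these functions are H\"older continuous with every exponent below one.

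\subsection{Construction of the initial condition}

\begin{lemma}\label{l:data}
Let $U\neq0$ have period $p$ and zero mean. There exist $u_0\in X_\omega$, powers of two $h_q<H_q$ tending to zero, amplitudes $e_q\to0$, and families $\mathcal W_q$ of dyadic subintervals of $[0,1]$ of length $H_q$, with the following properties.
\begin{enumerate}
\item[(a)] $e_q\geq h_q$ and $h_q\,(1/e_q+\log_2(1/h_q))\leq H_q/q$.
\item[(b)] In each interval of $\mathcal W_q$, the averages of $u_0$ on the mesh $h_q$ equal $e_qU_j$, except for at most $p$ cells at each end.
\item[(c)] The intervals of $\mathcal W_q$ have total length at least $\frac12$, and the supremum of $|u_0|$ on their union tends to zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K=\|U\|_\infty$, $\eta_q=2^{-q-2}$, $h_0=1$ and $\phi(x)=\max(2-4|x|,0)$. We construct $u_0=\sum_{q\geq1}v_q$ by induction. The support of each $v_q$ will be a finite union of intervals of total length at most $\eta_q$.

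Suppose that $v_1,\dots,v_{q-1}$ are given. Their supports have total length less than $\frac14$. We can therefore choose a power of two $H_q\leq h_{q-1}$ such that the dyadic subintervals of $[0,1]$ of length $H_q$ which avoid these supports have total length at least $\frac12$. These intervals form $\mathcal W_q$.

Next choose a power of two $h_q<H_q$ and set $e_q=\eta_q^3\,\omega(h_q)/K$. Since $\omega(d)/d\to\infty$, property (a) holds if $h_q$ is small enough. In each interval of $\mathcal W_q$, take a block of consecutive cells which consists of complete periods and leaves out at most $p$ cells at each end. Let $J_q$ be the set of all these cells, and put
\[
v_q(x)=\frac{e_q}{\eta_q}\sum_{j\in J_q}U_j\,\phi\Big(\frac{x-x_j}{\eta_qh_q}\Big).
\]
The average of $v_q$ on a cell $j\in J_q$ is $e_qU_j$, and its support has the required form.

By concavity, $\omega(d)\geq\omega(h_q)\min(1,d/h_q)$. Hence
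\[
|v_q(x)-v_q(y)|\leq\frac{4Ke_q}{\eta_q^2}\min\Big(1,\frac{|x-y|}{h_q}\Big)\leq4\eta_q\,\omega(|x-y|).
\]
Also $\|v_q\|_\infty\leq2\eta_q^2\omega(1)$. The series thus converges uniformly, and $u_0\in X_\omega$ because $\sum_q4\eta_q=1$.

The functions $v_i$ with $i<q$ vanish on the intervals of $\mathcal W_q$, which gives (c). For $i>q$, the function $v_i$ has zero mean on every dyadic interval of length $H_i\leq h_q$, and hence on every cell of the mesh $h_q$. This gives (b).
\end{proof}

We also need a bound on the number of steps required for growth. Let $s_0=e<Q$ and $c>0$, and suppose that $s_{n+1}\geq s_n+cs_n^2$ as long as $s_n<Q$. Before reaching $Q$, the sequence spends at most $1+1/(c2^ie)$ steps in $[2^ie,2^{i+1}e)$. So $s_n\geq Q$ for some
\begin{equation}\label{count}
n\leq n_*:=\frac2{ce}+\log_2\frac Qe+1 .
\end{equation}
We shall use (\ref{count}) with $e=e_q$, a constant $c$ independent of $q$, and $Q\leq h_q^{-3}$. Property (a) then gives
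\begin{equation}\label{window}
n_*h_q=O(H_q/q).
\end{equation}

Call \emph{core} the middle half of an interval of $\mathcal W_q$. During $n_*$ steps, information travels over at most $\sigma kn_*=o(H_q/h_q)$ cells. Consequently, if $U$ satisfies (\ref{ray}) and $q$ is large, then
\begin{equation}\label{core}
u_j^n=s_nU_j\quad\text{on every core},\qquad n\leq n_* .
\end{equation}
Here $s_n$ is the Runge--Kutta solution of $h\,ds/dt=g(s)$, with $s_0=e_q$ and the time steps of the full computation. The identity holds as long as the scalar stage values are positive. It requires no information on the solution elsewhere.

\subsection{The case of ENO schemes}

\begin{theorem}[Divergence of ENO]\label{t:div}
Let $k\geq3$ and use the Godunov flux. There exist $u_0\in X_\omega$ and meshes $h=h_q\to0$ such that the following holds for every method (\ref{rk}) and every $\mu>0$.
\begin{enumerate}
\item[(i)] With adaptive steps, $\sup\{\|u^n\|_\infty:\ t_n\leq T\}\to\infty$ for every $T>0$.
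\item[(ii)] With fixed steps, for every $t>0$, the functions $u_h(t)$ are supported in a fixed bounded set and $\int x\,u_h(x,t)\,dx\to+\infty$. In particular, $\|u_h(t)\|_{L^1}\to\infty$, and $u_h(t)$ has no limit in the sense of distributions.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{l:data} to the profile of Theorem~\ref{t:eno}. The scalar stage values are positive and (\ref{step}) holds.

(i) Fix $Q>0$, and define $n_*$ by (\ref{count}) with $c=\lambda\mu/Q$. For large $q$, (\ref{core}) gives $\|u^n\|_\infty\geq s_n$ for $n\leq n_*$. If we had $\|u^n\|_\infty<Q$ for all these $n$, then $\Delta t_n\geq\mu h/Q$, and (\ref{step}) and (\ref{count}) would give $s_n\geq Q$ for one of them. This is a contradiction, so $\|u^n\|_\infty\geq Q$ for some $n\leq n_*$. Since $\Delta t_l\leq\mu h/s_l$ for $l\leq n$, the proof of (\ref{time}) applies. It gives $t_n\leq(1+\lambda\mu)h_q/(\lambda e_q)$, which tends to zero by (a).

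(ii) The support of $u_h(t)$ lies within distance $\sigma kt/\mu$ of $[0,1]$. Define the accumulated flux
\[
G^n_{j+1/2}=\sum_{l<n}\Delta t_l\sum_ib_i\,F_{j+1/2}(u^{l,(i)}),
\]
where $u^{l,(i)}$ are the stages of step $l$. The Godunov flux for the Burgers equation is nonnegative, so $G^n_{j+1/2}$ is nonnegative and nondecreasing in $n$. It vanishes for all but finitely many $j$. Conservation and summation by parts give
\begin{equation}\label{moment}
h(u_j^n-u_j^0)=G^n_{j-1/2}-G^n_{j+1/2},\qquad
\int x\,(u_h^n-u_h^0)\,dx=h\sum_jG^n_{j+1/2}.
\end{equation}
Apply (\ref{count}) with $c=\lambda\mu$ and $Q=h^{-3}$. There is $n_1\leq n_*$ with $s_{n_1}\geq h^{-3}$, and $t_{n_1}=\mu hn_1\to0$ by (\ref{window}). Choose a cell $j$ in a core with $U_j=1$. By (\ref{core}) and (\ref{moment}), $G^n_{j-1/2}\geq h(h^{-3}-e_q)$ for $n=n_1$, and hence for every $n\geq n_1$. Therefore
\[
\int x\,(u_h^n-u_h^0)\,dx\geq h^{-1}-h^2e_q\qquad\text{for all }n\geq n_1 .
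\]
Since $\int x\,u_h^0\,dx$ is bounded, the result follows.
\end{proof}

With fixed steps, the growing solution eventually violates the CFL condition. Part (i) shows that this violation is not the cause of the growth.

\subsection{The case of WENO schemes}

\begin{theorem}[Nonconvergence of WENO]\label{t:wenodiv}
There exist $u_0\in X_\omega$ and meshes $h=h_q\to0$ with the following property. Let $r\geq3$ and $\varepsilon>0$, use the Godunov, EO or LLF flux, and use any method (\ref{rk}) with fixed steps $\Delta t=\mu h$. Then the entropy solution $u$ satisfies, for every $T>0$,
\[
\liminf_{q\to\infty}\ \max_{t_n\leq T}\|u_h^n-u(t_n)\|_{L^1}\geq\frac{s_*}6,\qquad
s_*=\min\Big(\frac{c_*\sqrt\varepsilon}2,\ \frac1{8\gamma\mu\bar a}\Big),
\]
where $\bar a=\max(1,\max_i\sum_la_{il})$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{l:data} to $U^*$. Suppose that $0<s_n\leq s_*$. By (\ref{gamma}) and induction over the stages, all stage amplitudes lie in $[s_n,2s_n]$, because $8\gamma\mu\bar as_n^2\leq s_n$. Hence $s_{n+1}\geq s_n+\frac12\gamma\mu s_n^2$.

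For large $q$ we have $e_q<s_*$. Let $n$ be the first index with $s_n\geq s_*$. By (\ref{count}) and (\ref{window}), $n\leq n_*$ and $t_n\to0$. Let $C_q$ be the union of the cores, which has length at least $\frac14$. The mean value of $|U^*|$ is $\frac23$ and $H_q/h_q\to\infty$, so (\ref{core}) gives
\[
\|u_h^n\|_{L^1(C_q)}\geq s_*/6-o(1).
\]
On the other hand, by (c) and the continuity of $u$ in time,
\[
\|u(t_n)\|_{L^1(C_q)}\leq\|u(t_n)-u_0\|_{L^1}+\sup_{C_q}|u_0|\to0 .
\]
The triangle inequality concludes the proof.
\end{proof}

\section{Concluding remarks}\label{s:concl}

For convex fluxes, the finite volume ENO schemes of order at least three with the Godunov flux lack both properties required by a general convergence theorem. Their strong limits may violate the entropy condition, and for the Burgers equation their solutions may become unbounded from a fixed continuous initial condition. The finite volume WENO schemes of order at least five with a fixed $\varepsilon$ also fail to converge, with each of three standard monotone fluxes.

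The examples are special, and they do not contradict the good behavior of these schemes in ordinary computations. We make no claim about the stability of the profiles under perturbations. The error exhibited for WENO schemes is proportional to $\sqrt\varepsilon$, and is thus small in practice. For the fixed datum of Theorem~\ref{t:wenodiv}, it is obtained at times which tend to zero. Its persistence at later times is proved only for the semi-discrete scheme and the mesh-dependent data of Theorem~\ref{t:weno}.

Our arguments do not decide convergence for a fixed Burgers datum of bounded variation. Nor do they cover biased ENO stencils, finite difference formulations, or WENO weights with $\varepsilon\to0$ as $h\to0$. They show that a convergence theorem must use such a restriction or modification, or another stabilizing mechanism.

\appendix
\section{Profiles of period eight}

We prove Theorem~\ref{t:eno} for $k=3,4,5$. The sequence (\ref{eight}) is odd about the cells $0$ and $4$, so it suffices to study the cells $0,\dots,4$.

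\subsection{Stencils}

Assume that
\begin{equation}\label{range}
a\geq2.4,\qquad 0.3\leq b\leq1.2 .
\end{equation}
The differences of $U$ are as follows.
\[
\begin{array}{c|cccc}
c&\frac12&\frac32&\frac52&\frac72\\ \hline
\delta U&a&b-a&1-b&-1\\
\delta^3U&b-2a&3a-3b+1&-a+3b-3&2-b
\end{array}
\]
\[
\begin{array}{c|ccccc}
c&0&1&2&3&4\\ \hline
\delta^2U&0&b-2a&a-2b+1&b-2&0\\
\delta^4U&0&5a-4b+1&-4a+6b-4&a-4b+5&0
\end{array}
\]
Under (\ref{range}), we have $5a-4b+1>0$ and
\[
\begin{gathered}
a>a-b>|1-b|,\qquad 1>|1-b|,\qquad 2a-b>a-2b+1>2-b>0,\\
3a-3b+1>a-3b+3>2-b,\qquad 4a-6b+4>a-4b+5>0 .
\end{gathered}
\]
The centers $(c_1,\dots,c_5)$ selected by (\ref{select}) for the cells $1$, $2$ and $3$ are therefore
\[
(1,\tfrac32,2,\tfrac52,3),\qquad(2,\tfrac52,3,\tfrac72,4),\qquad(3,\tfrac52,3,\tfrac72,4).
\]
Lemma~\ref{l:trap} applies to the cells $0$ and $4$. In particular, no polynomial depends on the treatment of ties, and the reconstruction has the same symmetries as $U$. Thus $N(U)$ is odd about the cells $0$ and $4$.

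\subsection{Traces}

Write $y_j=u^-_{j+1/2}$ and $y_j^+=u^+_{j+1/2}$. The stencils above give the following values.
\[
\begin{array}{c|ccc}
&k=3&k=4&k=5\\ \hline
y_0&a/2&(8a-b)/12&(8a-b)/12\\
y_1&(2a+5b-1)/6&(3a+13b-5)/12&(12a+77b-40)/60\\
y_2&(2b+5)/6&(b+4)/4&(b+4)/4\\
y_3&(5-b)/6&(8-b)/12&(8-b)/12\\ \hline
y_0^+&(11a-7b+2)/6&(25a-23b+13)/12&(137a-163b+125)/60\\
y_1^+&(11b-7)/6&(25b-20)/12&(25b-20)/12\\
y_2^+&y_2&y_2&y_2\\
y_3^+&1/2&y_3&y_3
\end{array}
\]
If
\begin{equation}\label{upwind}
y_j>0\quad\text{and}\quad y_j^+>-y_j,\qquad 0\leq j\leq3,
\end{equation}
then $F_{j+1/2}=\frac12y_j^2$ by (\ref{god}). The equation $N(U)=\lambda U$ then reduces to
\begin{equation}\label{system}
y_2^2-y_3^2=2\lambda,\qquad y_1^2-y_2^2=2\lambda b,\qquad y_0^2-y_1^2=2\lambda a .
\end{equation}

\subsection{Solution of the reduced equations}

The first equation in (\ref{system}) gives
\[
2\lambda=\frac{b(b+10)}{12}\quad(k=3),\qquad 2\lambda=\frac{(b+1)(b+10)}{18}\quad(k=4,5),
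\]
so $\lambda>0$. The second equation holds with $y_1=(y_2^2+2\lambda b)^{1/2}$, which is an increasing function of $b$. The formula for $y_1$ in the table then defines $a$ as a continuous function of $b$. It remains to find a zero of $\Phi(b)=y_0^2-y_1^2-2\lambda a$. Each evaluation involves only one square root, and gives the following rounded values.
\[
\begin{array}{c|c|cccr}
k&b&2\lambda&y_1&a&\Phi\\ \hline
3&0.3&0.2575&0.9738&2.6715&0.148\\
3&0.4&0.3467&1.0359&2.6077&-0.277\\ \hline
4&0.8&1.0800&1.5179&4.2716&0.817\\
4&1.0&1.2222&1.6687&4.0083&-0.981\\ \hline
5&1.0&1.2222&1.6687&5.2604&2.507\\
5&1.2&1.3689&1.8256&4.7611&-0.400
\end{array}
\]
By the intermediate value theorem, $\Phi$ has a zero in $(0.3,0.4)$, $(0.8,1)$ and $(1,1.2)$ for $k=3$, $4$ and $5$, respectively.

It remains to check (\ref{range}) and (\ref{upwind}) at this zero. Using the value of $y_1$ at the left end of the interval and that of $b$ at the right end, we obtain, respectively,
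\[
a\geq\frac{6(0.973)-1}2>2.4,\qquad
a\geq\frac{12(1.517)-8}3>3.4,\qquad
a\geq\frac{60(1.668)-52.4}{12}>3.9 .
\]
This proves (\ref{range}). All the $y_j$ are then positive, and so are the $y_j^+$, with one exception. For $k=3$, the trace $y_1^+$ is negative, but $y_1^+\geq-3.7/6>-0.97>-y_1$. Thus (\ref{upwind}) holds in every case, and the proof is complete.

\end{document}
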